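\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\SNR{{\textrm{SNR}}}
\def\sinc{{\textrm{sinc}}}

\title{On blind searches for drifting signals: the sensitivity limit and a statistic that attains it.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the weakest signal detectable in Gaussian noise when its phase steps and frequency drift are only known to be bounded. Without drift, a quadratic loosely coherent statistic is of optimal order. With drift no quadratic statistic is, and the limit is attained by a higher order ``chain'' statistic computable in nearly linear time. The same proofs show that the threshold for detecting a directed path of length $n$ in a planar lattice is of order $(\log n\log\log n)^{-1/2}$. This improves both previously known bounds and closes the gap between them.
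\end{abstract}

\section{Introduction}

A search for continuous gravitational waves must accept signals whose phase evolution is only partly known. Dergachev \cite{D10} proposed to treat a whole family of such signals at once by averaging the coherent power over it. The outcome is a {\em loosely coherent} statistic
\begin{equation}
\label{eqn:kernel}
P=\sum_{k,l}a_k^*a_lK_{kl}
\end{equation}
in the coefficients $a_k$ of successive short Fourier transforms (SFTs). For phase steps bounded by $\delta$, that paper argues from filtering theory and simulation that the signal-to-noise ratio (SNR) grows as $\delta^{-1/2}$. It shows optimality only for an idealized band-limited family.

Later work made such sums much faster \cite{D12,D18}, and cross-correlation searches use the same form \cite{CC}. When the frequency itself drifts, powers from consecutive stretches are linked by dynamic programming \cite{D18,HMM}. These methods are compared through injections \cite{CM}, which cannot tell how much better some other method might be.

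The sharpest rigorous results we know concern an abstraction of the time-frequency plane: a lattice of unit Gaussians whose mean is raised by $\mu$ along an unknown directed path of length $n$. For a known starting point, Arias-Castro, Cand\`es, Helgason and Zeitouni \cite{ACHZ} proved that detection is
\[
\textrm{possible if }\ \mu\gg\frac1{\sqrt{\log n}},\qquad
\textrm{impossible if }\ \mu\ll\frac1{\log n\sqrt{\log\log n}} .
\]
Chatterjee and Zeitouni \cite{CZ} showed that $\mu\ge C/\sqrt{\log n}$ suffices even when the start is unknown.

We show that neither bound is sharp. We find the true order, both on the lattice and for a family of phases that contains the one in \cite{D10}.

Several ingredients are borrowed. Multilinear sums over chains come from the work of Berger and Lacoin on polymers \cite{BL}, and polynomial statistics were applied to path detection in \cite{CZ}. Examining a Lipschitz function where its slope is nearly maximal is a device from differentiability theory \cite{Preiss}. The lower bound follows the second moment method \cite{IS,ACHZ} with unpredictable paths \cite{BPP}, and one layer of our random track is that of H\"aggstr\"om and Mossel \cite{HM}. The new parts are the narrowing kernel of section \ref{sec:chain}, the bounded martingale of section \ref{sec:track}, and the count of encounters in section \ref{sec:count}.

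\section{Statement of the problem}

The data are
\begin{equation}
a_k=he^{i\phi_k}+\xi_k,\qquad k=0,\dots,N-1,
\end{equation}
where the $\xi_k$ are independent circular complex Gaussians with $\E|\xi_k|^2=1$. The phases belong to $S=S(\delta,\epsilon)$ if there are real frequencies $\omega_k$ with
\begin{equation}
|\phi_{k+1}-\phi_k-\omega_k|\le\delta,\qquad |\omega_{k+1}-\omega_k|\le\epsilon .
\end{equation}
The subfamily $S_0$ also requires $|\omega_0|\le\sqrt\epsilon$. It describes a follow-up, while $S$ describes a search that is blind in frequency. For $\epsilon=0$, $S_0$ is the family of limited phase evolution of \cite{D10}.

Put
\begin{equation}
b=\max(\delta,\sqrt\epsilon),\qquad n=\frac{N\epsilon}{b},\qquad \Lambda(n)=\log(n+16)\,\log\log(n+16).
\end{equation}
Here $b$ is the instantaneous bandwidth and $n$ is the number of bandwidths through which the signal can drift. We assume $1/N\le b\le\pi$ and $N\epsilon\le1$. The last condition keeps the total drift within one SFT bin.

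Fix $\alpha,\beta>0$ with $\alpha+\beta<1$. The {\em sensitivity limit} $h_*$ of a family is the infimum of those $h$ for which some test has false alarm probability at most $\alpha$, and false dismissal probability at most $\beta$ for every member of the family. Positive constants $c$, $C$, $n_0$ depend at most on $\alpha$ and $\beta$. The values of $c$ and $C$ may change from line to line.

\begin{theorem}
\label{thm:main}
(a) The sensitivity limit of $S_0$ satisfies
\begin{equation}
\label{eqn:main}
c\left(\frac bN+\frac{\epsilon}{\Lambda(n)}\right)\le h_*^4\le C\left(\frac bN+\frac{\epsilon}{\Lambda(n)}\right).
\end{equation}
The same holds for $S$ if $n\ge n_0$ and $\log(1/b)\le e^{\sqrt{\log n}}$. In both cases the upper bound is attained with $O(N\log^4N)$ arithmetic operations.

(b) If $n\ge2$, then for every nonzero Hermitian kernel there is a signal in $S_0$ on which the statistic (\ref{eqn:kernel}) has $\SNR^2\le Ch^4\epsilon^{-1}\log n$.
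\end{theorem}

As in \cite{D10}, the SNR is the shift of the mean divided by the standard deviation in noise. For $\epsilon=0$, part (a) proves that no test improves the order of the $\delta^{-1/2}$ law. This is the rate familiar from nonparametric testing \cite{IS}. For large $n$, part (b) shows that every kernel has worst case SNR of order at most $(\log\log n)^{-1/2}$ at an amplitude that our test detects reliably.

For the lattice model fix $a\ge0$. The sites are $(t,f)$ with $0\le t<n$, $|f|\le t+an$ and $f\equiv t \pmod 2$. Each carries an independent $N(0,1)$ variable. A signal adds $\mu$ along a path that starts at $t=0$ and has steps $(1,\pm1)$. The risk of a test is its false alarm probability plus its worst false dismissal probability.

\begin{theorem}
\label{thm:lattice}
There is an absolute constant $C$ such that the minimal risk tends to $0$ if $\mu^2\log n\log\log n\ge C$. It tends to $1$ if $\mu^2\log n\log\log n\to0$.
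\end{theorem}

\section{Implementation of chain statistics}

\subsection{The limits of averaging}

We start with Theorem \ref{thm:main}(b). With $x_k=e^{i\phi_k}$ we have $\SNR=h^2x^*Kx/\|K\|$, where the norm is that of Frobenius. Take $\phi_k=Ak+Bk^2/2$, with $A$ and $B$ independent and uniform on $[-\delta,\delta]$ and $[-\epsilon,\epsilon]$. These phases lie in $S_0$, and $\Gamma=\E xx^*$ has entries
\[
\Gamma_{kl}=\sinc(\delta(k-l))\,\sinc(\epsilon(k^2-l^2)/2),\qquad \sinc\,y=\frac{\sin y}{y}.
\]
The sum of $\Gamma_{kl}^2$ over $k+l=s$ is at most
\[
1+C\min\left(s,\frac1\delta,\frac1{\epsilon s}\right)\le1+C\min\left(\frac1b,\frac1{\epsilon s}\right).
\]
Summing over $s<2N$ and using $N\le1/\epsilon$ gives $\|\Gamma\|^2\le C\epsilon^{-1}\log n$. Some signal has $x^*Kx\le\mathrm{tr}\,K\Gamma\le\|K\|\|\Gamma\|$. This proves the claim, with a negative shift counted as zero SNR.

For the non-negative kernels produced by averaging, vanishing SNR does mean failure. The signal-noise cross term has variance $2h^2x^*K^2x\le2\,\SNR\,\|K\|^2$, so the signal changes $P$ by $o(\|K\|)$ in probability. In noise, $P$ is a sum of independent exponentials. Its density is therefore log-concave and bounded by the reciprocal $1/\|K\|$ of its standard deviation. Hence the signal changes the probability of crossing any threshold by $o(1)$.

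\subsection{Nearly straight stretches}

A better statistic uses the fact that every track of bounded slope is unusually straight somewhere. A {\em track} is an integer sequence $\gamma_0,\dots,\gamma_{2^J}$ with $|\gamma_{t+1}-\gamma_t|\le1$. A dyadic interval has the form $[m2^i,(m+1)2^i)\subset[0,2^J)$ with $i\ge0$.

\begin{lemma}
\label{lem:straight}
For every track there are a dyadic interval $[t_*,t_*+T)$ with $T=2^j$, $j\ge J/2$, and a slope $v\in J^{-1}\Z\cap[-1,1]$ such that, for $1\le\ell\le T$,
\begin{equation}
\label{eqn:straight}
\sum_{t=t_*}^{t_*+T-\ell}|\gamma_{t+\ell}-\gamma_t-v\ell|\le17\,Tu_\ell,\qquad u_\ell=\frac\ell J\log_2\frac{32T}{\ell}.
\end{equation}
\end{lemma}

\begin{proof}
Let $m_i\in[-1,1]$ be the largest mean slope of $\gamma$ on a dyadic interval of length $2^i$. Choose $j$ to maximize $m_j+4j/J$. The maximum is at least $3$, so $j\ge J/2$. Take an interval attaining $m_j$ and put $g(t)=\gamma_t-m_jt$. Then $g$ has equal values at its two ends. By the choice of $j$, the increment of $g$ over any dyadic interval of length $2^i$ is at most $4\cdot2^i(j-i)/J$.

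Let $2^{i_0}\le\ell<2^{i_0+1}$. An interval of length $\ell$ is a disjoint union of dyadic intervals, at most two of each length. The increment of $g$ over it is thus at most $(4/J)(\ell(j-i_0)+4\cdot2^{i_0})\le4u_\ell$.

Extend $g$ periodically from the chosen interval. Since $u_\ell$ increases with $\ell$, all increments of lag $\ell$ are at most $8u_\ell$. They sum to zero over a period, so their absolute values sum to at most $16Tu_\ell$. Rounding $m_j$ to $v$ adds at most $T\ell/J\le Tu_\ell$.
\end{proof}

\subsection{Chain sums}
\label{sec:chain}

Suppose we have real scores $Y_{t,f}$ for times $0\le t<2^J$ and channels $f\in\Z/F\Z$, where $F\ge3\cdot2^J$ and $J$ is large. Put
\[
q=\lceil\sqrt J\,\rceil,\qquad R=2^{7q}.
\]
A {\em template} consists of
\begin{itemize}
\item a dyadic time interval of length $T=2^j$ with $j\ge J/2$,
\item a band of channels $[(i-1)T,(i+2)T)$ with integer $0\le i<F/T$,
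\item a slope $v\in J^{-1}\Z\cap[-1,1]$.
\end{itemize}
There are at most $F4^J$ templates. We cut each one into $R$ {\em slabs} of duration $T/R$.

The kernel is matched to Lemma \ref{lem:straight}. For integer lags $1\le\ell\le T/(2qR)$ let
\begin{equation}
{\cal K}(\ell,d)=\frac1{w_\ell}\exp\left(-\frac{|d-v\ell|}{w_\ell}\right),\qquad w_\ell=1+68u_\ell,\qquad G=\sum_\ell\frac1{w_\ell},
\end{equation}
and let ${\cal K}=0$ at other lags. The {\em chain sum} of a slab is
\begin{equation}
Q=\sum_{x_0,\dots,x_q}Y_{x_0}\cdots Y_{x_q}\prod_{i=1}^q{\cal K}(x_i-x_{i-1}),
\end{equation}
where the $x_i=(t_i,f_i)$ run over its cells. Only chains with increasing times contribute, so $Q$ is multilinear.

An octave $T2^{-s-1}<\ell\le T2^{-s}$ of allowed lags exceeding $J$ contributes at least $J/(138(s+6))$ to $G$. For large $J$ all $s$ from $9q$ to $J/3$ qualify, and therefore
\begin{equation}
\label{eqn:G}
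G\ge cJ\log J .
\end{equation}
A cone of fixed opening, $w_\ell\propto\ell$, would give only $G$ of order $J$. This is the source of the gain over \cite{ACHZ,CZ}.

By (\ref{eqn:G}) we can fix an absolute $C_0$ so that $\mu_0^2=C_0/(J\log J)$ satisfies $\mu_0^2G\ge2^{16}e^2$. Put
\begin{equation}
M=\frac T{2R}\,\mu_0^{q+1}(G/e)^q .
\end{equation}
A slab is {\em flagged} if $|Q|\ge M/2$. The {\em chain test} reports a detection if some template has at least $3^q$ flagged slabs.

\begin{proposition}
\label{prop:upper}
Let the scores be independent under each hypothesis. In noise let them have mean $0$ and variance at most $1$. With a signal, suppose that all scores satisfy $\E Y\ge0$ and $\E(Y-\E Y)^4\le9(\mathrm{Var}\,Y)^2$, and that $\E Y_{t,\gamma_t}\ge\mu_0$ along some track. Then for large $J$ the false alarm probability is at most $F4^J2^{-3^q}$. The false dismissal probability tends to $0$ uniformly as $J\to\infty$.
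\end{proposition}

The proof is in section \ref{sec:upper}.

\section{Practicalities of the gravitational wave searches}
\label{sec:practical}

We now build scores from the $a_k$. Let $n$ be large, so that $b\le1/n$ is small. Put
\[
L=\left\lceil\frac1{4b}\right\rceil,\qquad D=\left\lfloor\frac b{\epsilon L}\right\rfloor\ge1,\qquad J=\lfloor\log_2n\rfloor-4 .
\]
Cut the data into segments of $L$ SFTs and apply the unitary discrete Fourier transform to each. Row $t$ consists of $D$ consecutive segments with transforms $\hat a_{t,1,f},\dots,\hat a_{t,D,f}$, and
\begin{equation}
Y_{t,f}=\frac1{\sqrt D}\sum_{i=1}^D\left(|\hat a_{t,i,f}|^2-1\right).
\end{equation}
Each score is thus a centered statistic of the form (\ref{eqn:kernel}). Since $DL\le b/\epsilon$, there is room for $2^J$ rows. There are $L\ge n/4\ge3\cdot2^J$ channels.

The scores are independent, with mean $0$ and variance $1$ in noise. If the signal puts total power $s$ into a cell, the sum of the $D$ powers has cumulants
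\begin{equation}
\label{eqn:cumulants}
\kappa_r=(r-1)!\,(D+rs).
\end{equation}
Hence $\E Y=s/\sqrt D\ge0$ and $\kappa_4\le6\kappa_2^2$, which is the fourth moment condition.

Let $\gamma_t$ be the integer nearest to $L\omega_{tDL}/2\pi$. This is a track because $Lb/2\pi<1$. Within row $t$ every phase step is within $2b$ of $\omega_{tDL}$. On one segment the phase is therefore within $2b(L-1)\le1/2$ of a linear function whose slope is within $\pi/L$ of the frequency of channel $\gamma_t$. That channel receives power at least $h^2L(2/\pi-1/2)^2$. Since $L^2D\ge1/(8\epsilon)$,
\begin{equation}
\label{eqn:score}
\E Y_{t,\gamma_t}\ge c\,h^2/\sqrt\epsilon .
\end{equation}

In physical units $\epsilon=2\pi\dot f_{\max}\Delta t^2$, where $\Delta t$ is the SFT spacing and $\dot f_{\max}$ bounds the unmodeled drift from spindown mismatch, orbital motion or spin wandering. For one year of $1800$~s SFTs, $\dot f_{\max}=10^{-12}$~Hz/s and $\delta=0$, we get $N\epsilon\approx0.36$ and $n\approx80$. Our constants are not optimized and the analysis of the chain test needs far larger $n$. Its advantage is asymptotic, and we claim no numerical gain for present runs.

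\section{Efficient computation of chain sums}

There is no need to enumerate chains. On a slab put $B_0=Y$ and
\begin{equation}
B_i(x)=Y_x\sum_y{\cal K}(x-y)B_{i-1}(y).
\end{equation}
Then $Q=\sum_xB_q(x)$. Each step is a convolution, which a zero-padded fast Fourier transform evaluates in $O(J)$ operations per cell.

For fixed $(j,v)$ each cell belongs to a bounded number of slabs, and there are $O(J^2)$ such pairs. The cost is $O(2^JF\,qJ^3)$. Here $2^JF\le N$, and forming the scores costs $O(N\log N)$. This gives the operation count in Theorem \ref{thm:main}.

\section{Sensitivity estimates}

\subsection{What the chain test detects}
\label{sec:upper}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
{\em Noise.} Distinct chains are orthogonal, and
\[
\sum_d{\cal K}(\ell,d)^2\le\frac{1+w_\ell}{w_\ell^2}\le\frac2{w_\ell}.
\]
A slab has $3T^2/R$ cells, so $\E Q^2\le3T^2(2G)^q/R$. By Chebyshev's inequality, the probability that a given slab is flagged is at most a number $p_0$ with
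\[
Rp_0=\frac{48R^2}{\mu_0^2}\left(\frac{2e^2}{\mu_0^2G}\right)^q\le\frac{48\cdot2^{-q}}{\mu_0^2}\le\frac12
\]
for large $J$. The slabs of a template are independent, so $3^q$ flags occur with probability at most $(Rp_0)^{3^q}\le2^{-3^q}$. Now sum over templates.

{\em Mean with a signal.} Take the interval and slope of Lemma \ref{lem:straight}, with a band that contains the track. All chains have non-negative expectation. We keep only those that lie on the track and start in the first half of a slab. Such chains cannot leave the slab.

Choose $t_0$ uniformly from the $T/2$ times in these first halves. Choose lags $\ell_1,\dots,\ell_q$ independently, with probabilities $1/(Gw_\ell)$. Put $t_i=t_{i-1}+\ell_i$ and
\[
W=\sum_{i=1}^q\frac{|\gamma_{t_i}-\gamma_{t_{i-1}}-v\ell_i|}{w_{\ell_i}} .
\]
Given the lags, each $t_{i-1}$ is uniform on a set of $T/2$ times. Thus (\ref{eqn:straight}) gives $\E W\le q/2$. By Markov's inequality at least half of the slabs have $\E(W\,|\,\textrm{slab})\le q$. For these, Jensen's inequality gives
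\[
\E Q\ge\frac T{2R}\,\mu_0^{q+1}G^q\,\E(e^{-W}\,|\,\textrm{slab})\ge M .
\]

{\em Fluctuations with a signal.} We use the standard induction behind Bonami's lemma \cite{OD}. Let $Z$ have mean $0$, variance $1$ and $\E Z^4\le9$, so that $|\E Z^3|\le3$. If $Z$ is independent of $(A,B)$, then
\[
\E(A+ZB)^4\le\E A^4+12\,\E A^2B^2+15\,\E B^4\le\left(\|A\|_4^2+6\|B\|_4^2\right)^2 .
\]
Induction on the number of variables gives $\|f\|_4^2\le6^d\|f\|_2^2$ for a multilinear polynomial $f$ of degree at most $d$ in such variables.

Written in the centered and normalized scores, $Q$ is such a polynomial with $d=q+1$. On the slabs selected above $\E Q^2\ge M^2$, so the Paley--Zygmund inequality yields
\[
\Prob(|Q|\ge M/2)\ge\Prob\left(Q^2\ge\tfrac14\E Q^2\right)\ge\tfrac9{16}\,36^{-q-1}.
\]
The number of flags therefore dominates a binomial variable of mean $(32/9)^q/128$. As $32/9>3$, it exceeds $3^q$ with probability tending to $1$.
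\end{proof}

The first half of Theorem \ref{thm:lattice} follows at once. Take $J=\lfloor\log_2n\rfloor$ and $F=O(n)$, and set the scores of missing sites to zero.

For the upper bound in (\ref{eqn:main}), first let $n\ge n_0$. By (\ref{eqn:score}), Proposition \ref{prop:upper} applies when $h^4\ge C\epsilon/\Lambda(n)$. For $S$ we use all $F=L$ channels, and the assumption on $b$ gives $F4^J2^{-3^q}\to0$. For $S_0$ we have $\gamma_0=0$, so the $F=3\cdot2^J$ channels nearest to zero suffice and no assumption is needed.

If $n<n_0$, all phase steps in $S_0$ are at most $b'=(n_0+2)b$. Sum the zero frequency powers of $D'=\lfloor N/L'\rfloor$ segments of length $L'=\lceil1/(2b')\rceil$. The phase varies by at most $1/2$ on a segment, so the total signal power is $s\ge h^2N/8$. By (\ref{eqn:cumulants}) and Chebyshev's inequality, $s\ge C\sqrt{D'}$ suffices. This holds when $h^4\ge Cb/N$.

\subsection{A track that is hard to follow}
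\label{sec:track}

Both lower bounds rest on the following statement.

\begin{proposition}
\label{prop:lower}
For $J\ge16$ there is a random $1$-Lipschitz function $\gamma$ on $[0,2^J]$, with $\gamma(0)=0$, that has the following property. For any fixed real sequence $c_t$, the number $H$ of times $t\in\{1,\dots,2^J\}$ with $|\gamma(t)-c_t|\le1$ satisfies
\begin{equation}
\E\binom Hp\le(CJ\log J)^p,\qquad p\ge1 .
\end{equation}
Consequently $\E e^{\lambda H}\le1+C\lambda J\log J$ for $0\le\lambda\le c/(J\log J)$.
\end{proposition}

The slope of $\gamma$ must stay bounded, yet spread by about $\Delta/J$ over any $\Delta$ consecutive scales. We arrange this by letting large moves spend the room that earlier small moves left unused. The recursion is a two-sided relative of Mandelbrot's cascade \cite{KP}.

A dyadic interval has {\em depth} $j$ if its length is $2^{J-j}$. Attach to each dyadic $I$ independent variables $\eta_I$ and $U_I$, uniform on $[-1,1]$. For a {\em level} $1\le j\le J$, let $I$ be the interval of depth $j-1$ containing $t$. Put $s_j(t)=\eta_I$ on its left half and $s_j(t)=-\eta_I$ on its right half.

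A level $j$ has {\em rank} $r$ if it is an odd multiple of $2^r$. For $r\ge1$ its {\em children} are $j-2^{r-1}$ and $j-3\cdot2^{r-1}$, both of rank $r-1$. A level of rank $r$ has exactly one parent, which is $j+2^r$ or $j+3\cdot2^r$. Its descendants lie in $(j-3\cdot2^r,j)$.

Put $V_j=0$ for $j\le0$. For $j\ge1$ of rank $r$, let $Z_j$ be the sum of $V_i$ over the children of $j$ (zero if $r=0$), and define the functions of $t$
\begin{equation}
\label{eqn:cascade}
V_j=Z_j+\tfrac12s_j\,(2^r-|Z_j|),\qquad X_j=\sum_{i=1}^j(V_i-Z_i).
\end{equation}
By induction $|Z_j|,|V_j|\le2^r$. The sum $X_j$ telescopes to the sum of those $V_i$, $i\le j$, whose parent exceeds $j$. There are at most two of these of each rank, so $|X_j|\le4J$. Hence
\begin{equation}
\gamma(t)=\frac1{6J}\int_0^t\Big(X_J(\tau)+\sum_{I\ni\tau}U_I\Big)d\tau
\end{equation}
is $1$-Lipschitz. The sum of the $U_I$ is the layer taken from \cite{HM}.

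\begin{lemma}
\label{lem:room}
If $j$ has rank $r$ and all its descendants are positive, then $\E\,(2^r-|Z_j(t)|)^{-1}\le C2^{-r}$.
\end{lemma}

\begin{proof}
The case $r=0$ is trivial. The law of $y_r=V_j(t)/2^r$ depends only on $r$ and is symmetric. We have $Z_j/2^r=(y'+y'')/2$ with independent copies $y',y''$ of $y_{r-1}$. So $\E y_r^2\le\frac12\E y_{r-1}^2+\frac1{12}$, and $\E y_r^2\le1/6$ by induction.

Put $z_r=1-|y_r|$. Then $\Prob(z_r<1/2)\le2/3$ and $z_0\ge1/2$. From (\ref{eqn:cascade}),
\[
2z_r\ge1-|Z_j|/2^r\ge(z'+z'')/2 ,
\]
so $\Prob(z_r<x)\le\Prob(z_{r-1}<4x)^2$. Iteration gives $\Prob(z_r<4^{-i}/2)\le(2/3)^{2^i}$ for all $i\ge0$. Thus $\E z_r^{-1}\le C$ for all $r$, and the second inequality in the display finishes the proof.
\end{proof}

Call an interval $g$ {\em long} if its length $\ell$ is at least $J$. Let $j_g$ be the least depth with $2^{J-j_g}\le\ell/J$, and let $A_g$ be the average of $X_{j_g}$ over $g$. Then $A_g$ depends only on those $\eta_I$ for which $I$ meets $g$ and $|I|>\ell/J$.

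On each interval of depth $i-1$ the function $Z_i$ is constant, so $V_i-Z_i$ has zero integral there. Hence $X_J-X_{j_g}$ has zero integral on intervals of depth $j_g$. It is bounded by $8J$, and only the two ends of $g$ contribute. Therefore
\begin{equation}
\label{eqn:trunc}
\left|\frac1\ell\int_gX_J-A_g\right|\le16 .
\end{equation}

\begin{lemma}
\label{lem:gap}
Let $g$ be long and $J^4\ell\le m\le2^J$. Condition on all $\eta_I$ except those for which $I$ meets $g$ and $|I|\le m/J$. Then for every $y$ the conditional probability of $|A_g-y|\le29$ is at most $C/\log_2(m/\ell)$.
\end{lemma}

\begin{proof}
Put $\Delta=\log_2(m/\ell)\ge16$. Call a level $j$ {\em free} if $\ell\le2^{J-j}\le m/(2J)$. On $g$, the values of $s_j$ at free levels have not been conditioned on. The free levels are consecutive, number at least $\Delta-\log_2J-2\ge\Delta/2$, and satisfy $0<j_g-j<\Delta$.

Choose $r$ with $\Delta/32<2^r\le\Delta/16$. The last $4\cdot2^r$ free levels include two of rank $r$, and all descendants of these two are free. The midpoints of intervals of depth $j-1$ are odd multiples of $2^{J-j}$. Midpoints belonging to our two levels are therefore at least $\ell$ apart. So for one of the two levels, call it $j$, no such midpoint is interior to $g$.

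Some interval $I$ of depth $j-1$ contains at least half of $g$. On $g\cap I$ we have $s_j=\pm\eta_I$ with a constant sign. Fix all variables except $\eta_I$. On $I$, the function $X_{j_g}$ depends on $s_j$ only through $V_j$ and its successive ancestors up to level $j_g$. The $i$-th ancestor is at least $j+(2^i-1)2^r$, while $j_g<j+32\cdot2^r$. So there are at most five of them.

Each map $Z\mapsto V$ in (\ref{eqn:cascade}) is increasing with slope at least $1/2$. Hence $A_g$ is monotone in $\eta_I$, with slope at least $2^{-7}(2^r-|Z_j|)$ in absolute value. The probability over $\eta_I$ is at most $29\cdot2^7/(2^r-|Z_j|)$. Finally, $Z_j$ depends only on free levels, and Lemma \ref{lem:room} bounds the average by $C2^{-r}\le C/\Delta$.
\end{proof}

\subsection{Counting encounters}
\label{sec:count}

The argument of \cite{ACHZ} exposes encounters in the order of time. We expose the gaps between them in the order of length.

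\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix $0=t_0<t_1<\dots<t_p\le2^J$ and put $c_0=0$. The gaps $g_i=[t_{i-1},t_i)$ have lengths $\ell_i$. If $|\gamma(t_i)-c_{t_i}|\le1$ for all $i$, then the increment of $\gamma$ over each gap is within $2$ of a prescribed number.

In each long gap select a dyadic $I_i\subset g_i$ with $|I_i|\ge\ell_i/4$, and condition on all unselected $U_I$. The requirement for that gap reads
\[
\left|\frac1{\ell_i}\int_{g_i}X_J+\frac{|I_i|}{\ell_i}U_{I_i}-y_i\right|\le\frac{12J}{\ell_i}
\]
with a constant $y_i$. Given the $\eta_I$, these events are independent and have probabilities at most $48J/\ell_i$. By (\ref{eqn:trunc}), the $i$-th is impossible unless the event $E_i=\{|A_{g_i}-y_i|\le29\}$ occurs.

Order the gaps by length, breaking ties by position. Form a binary tree with the longest gap as root, building the two subtrees in the same way from the gaps to its left and right. The parent of $g_i$ is then the shorter of the nearest longer gaps on its two sides, or the only one if just one side has a longer gap. Let $m_i$ be the length of the parent, with $m_i=2^J$ for the root.

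Suppose that $g_i$ is long, $I$ meets $g_i$, and $|I|\le m_i/J$. We claim that the events of longer gaps do not depend on $\eta_I$. The nearest longer gaps have length at least $m_i$, so their events involve only intervals longer than $m_i/J$. All other longer gaps lie beyond these and do not meet $I$.

We may therefore apply Lemma \ref{lem:gap} to the events $E_i$ successively, from the longest gap down. The probability of all $p$ encounters is at most $\prod_i\psi(\ell_i,m_i)$, where
\[
\psi(\ell,m)=\begin{cases}
1, & \ell<J,\\
48J/\ell, & \ell\ge J,\ \ell>m/J^4,\\
CJ/(\ell\log_2(m/\ell)), & J\le\ell\le m/J^4 .
\end{cases}
\]
Summing by octaves gives, for every $m\le2^J$,
\[
\sum_{\ell\le m}\psi(\ell,m)\le J+48J(1+4\log J)+CJ\sum_{s=1}^J\frac1s\le CJ\log J .
\]
There are at most $4^p$ binary trees on $p$ nodes. For each tree we sum over the lengths, starting from the leaves. This proves the bound on $\E\binom Hp$. The last assertion follows from $e^{\lambda H}=\sum_p(e^\lambda-1)^p\binom Hp$.
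\end{proof}

\subsection{What no test can detect}

Let $\cal L$ be the likelihood ratio averaged over a random signal from the family. By the Cauchy--Schwarz inequality every test has risk at least $1-\frac12(\E_0{\cal L}^2-1)^{1/2}$, where $\E_0$ refers to noise. A tilde will mark an independent copy of the signal.

On the lattice take $J=\lceil\log_2n\rceil$ and the path $f_t=2\lfloor(\gamma(t)+t)/2\rfloor-t$. It starts at $0$ and has steps $\pm1$. The equality $f_t=\tilde f_t$ implies $|\gamma(t)-\tilde f_t-1|\le1$. Conditioning on $\tilde f$ and using Proposition \ref{prop:lower}, we get
\[
\E_0{\cal L}^2=\E\exp\left(\mu^2\,\#\{t:f_t=\tilde f_t\}\right)\to1
\]
when $\mu^2J\log J\to0$. This completes the proof of Theorem \ref{thm:lattice}.

For Theorem \ref{thm:main} take $J=\max(16,\lceil\log_2(n+1)\rceil)$. Fix a smooth function $\chi$ that equals $1$ on $[0,1]$ and vanishes outside $(-1,2)$. With $\vartheta_m$ independent and uniform on $[0,2\pi]$, put
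\begin{equation}
\phi_k=\theta_k+\sum_{l<k}\Omega_l,\qquad
\Omega_l=\frac b2\,\gamma\!\left(\frac{l\epsilon}b\right),\qquad
\theta_k=\sum_m\vartheta_m\,\chi\!\left(\frac kL-m\right).
\end{equation}
Now $L=\lceil C_1/b\rceil$, with $C_1$ so large that the first and second differences of $\theta$ are bounded by $b$ and $b^2/2$. The steps of $\Omega$ are at most $\epsilon/2$. Hence $\phi\in S_0$: take $\omega_k=\Omega_k$ if $b=\delta$, and $\omega_k=\Omega_k+\theta_{k+1}-\theta_k$ if $b=\sqrt\epsilon$.

Let $\rho_m$ be the sum of $e^{i(\phi_k-\tilde\phi_k)}$ over the segment $mL\le k<\min((m+1)L,N)$. Then
\[
\E_0{\cal L}^2=\E\exp\Big(2h^2\sum_m\mathrm{Re}\,\rho_m\Big).
\]
Separate even and odd $m$ by the Cauchy--Schwarz inequality. Given everything except the $\vartheta_m$ of one parity, the $\rho_m$ of that parity have fixed moduli and independent uniform arguments. The Bessel function bound $I_0(x)\le e^{x^2/4}$ gives
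\begin{equation}
\label{eqn:second}
\E_0{\cal L}^2\le\E\exp\Big(4h^4\sum_m|\rho_m|^2\Big).
\end{equation}
Since $\sum_m|\rho_m|^2\le NL\le CN/b$, we obtain $h_*^4\ge cb/N$.

For the other term let $\epsilon>0$. On segment $m$ the steps of $\phi-\tilde\phi$ are within $2b+L\epsilon\le Cb$ of $\nu=\Omega_{mL}-\tilde\Omega_{mL}$, and $|\nu|\le N\epsilon\le1$. The terms of $\rho_m$ are therefore $e^{i\nu k}$ times a unimodular sequence of total variation at most $C$. Summation by parts gives $|\rho_m|\le\min(L,C/|\nu|)$. With $t=\lfloor mL\epsilon/b\rfloor+1$ this implies
\[
|\rho_m|\le\frac{C}{b\,(1+|\gamma(t)-\tilde\gamma(t)|)} .
\]
Each $t$ arises from at most $Cb^2/\epsilon$ segments. For $d\in\Z$ let $H_d$ be the count of Proposition \ref{prop:lower} with $c_t=\tilde\gamma(t)+d$, and let $\pi_d\propto(1+|d|)^{-2}$ be probabilities. The exponent in (\ref{eqn:second}) is at most $\lambda\sum_d\pi_dH_d$ with $\lambda=Ch^4/\epsilon$. By convexity and Proposition \ref{prop:lower},
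\[
\E_0{\cal L}^2\le\sum_d\pi_d\,\E e^{\lambda H_d}\le1+C\lambda J\log J
\]
whenever $\lambda\le c/(J\log J)$. Thus $h_*^4\ge c\epsilon/\Lambda(n)$. Both lower bounds also hold for $S\supset S_0$, and Theorem \ref{thm:main} is proved.

\section{Summary}

We have found the order of the best worst case sensitivity to signals with limited phase steps and limited frequency drift. While the drift stays within one bandwidth, the detectable amplitude is of order $(b/N)^{1/4}$ and a quadratic statistic attains it. After that it is of order $(\epsilon/(\log n\log\log n))^{1/4}$, so further data helps only logarithmically. Chain sums attain this limit and no single kernel does. No method, including dynamic programming, can improve on it by more than a constant factor.

Several questions remain open:
\begin{itemize}
\item The sharp constants in Theorems \ref{thm:main} and \ref{thm:lattice} are not determined.
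\item The chain test has not been implemented. Whether short chains with tuned thresholds help at $n\sim100$ would have to be settled by injections.
\item We assumed stationary noise and constant amplitude. Gaps and the antenna response call for weighted scores, which we have not analyzed.
\end{itemize}

\end{document}
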